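# Szegő-type asymptotics for the entanglement negativity of free fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the entanglement between two touching regions in the ground state of a free Fermi gas. Their logarithmic negativity is shown to obey an enhanced area law in every dimension, with the coefficient conjectured by Eisler and Zimborás. On the lattice, the distillable entanglement and the entanglement of formation and of purification all have two thirds of this leading term. In one dimension the remainder is bounded, which establishes the coefficient $c/4$ of Calabrese, Cardy and Tonni for the XX chain and the critical Ising chain.

## I. Introduction and Results

A formula conjectured by Widom [1] governs the entanglement between a large region and its complement in a free Fermi gas [2]. The ground state is encoded in the Fermi projection $P$ on $L^2(\mathbb R^d)$, which is the convolution with
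$$P(z):=(2\pi)^{-d}\int_\Gamma \mathrm dk\,e^{ik\cdot z}.\tag{1.1}$$
Here $\Gamma$ is the Fermi sea. The Rényi entropy of a region $\Lambda$ is $S_\alpha(\Lambda):=\operatorname{tr}h_\alpha(1_\Lambda P1_\Lambda)$, where $h_\alpha(\lambda):=(1-\alpha)^{-1}\ln[\lambda^\alpha+(1-\lambda)^\alpha]$ and $h_1$ is the limit $\alpha\to1$.

Let $d\ge2$, and let $\Lambda$ and $\Gamma$ be bounded Lipschitz domains whose boundaries are piecewise $C^1$ and piecewise $C^3$, respectively. Building on work of Sobolev [3], Leschke, Sobolev and Spitzer [4] proved that for every $\alpha>0$
$$S_\alpha(L\Lambda)=\frac{1+\alpha}{24\alpha}\,J(\partial\Lambda)\,L^{d-1}\ln L+o(L^{d-1}\ln L)\tag{1.2}$$
as $L\to\infty$. The geometry enters through the unit normals in
$$J(F):=(2\pi)^{1-d}\int_F\mathrm dS(x)\int_{\partial\Gamma}\mathrm dS(k)\,|n_x\cdot n_k|.$$
Müller and Schulte [5] showed, for a large class of test functions, that this asymptotics survives compactly supported potentials. Recent advances concern rougher test functions [6] and semiclassical Schrödinger operators [7].

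All these results deal with the bipartition of a pure state. If two regions $A$ and $B$ do not fill space, their joint state is mixed, and entropies no longer measure their entanglement. To describe this state, let $\mathfrak h_A,\mathfrak h_B$ be the one-particle spaces and $\mathcal F_A,\mathcal F_B$ the Fock spaces. The annihilation operators act on $\mathcal F_A\otimes\mathcal F_B$ by
$$a(f_A\oplus f_B):=a(f_A)\otimes1+(-1)^{N_A}\otimes a(f_B),\tag{1.3}$$
where $N_A$ is the number operator. The quasi-free operator $\rho_G$ with covariance $G$ is determined by
$$\operatorname{tr}\{\rho_G\,a^*(f_1)\cdots a^*(f_n)\,a(f'_m)\cdots a(f'_1)\}=\delta_{nm}\det\big(\langle f'_i,Gf_j\rangle\big).\tag{1.4}$$
The joint state is $\rho_G$ with $G=1_{A\cup B}P1_{A\cup B}$. The standard computable measure of its entanglement is the *logarithmic negativity* [8]
$$\mathcal E(A:B):=\ln\|\rho_G^{T_B}\|_1,$$
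where $T_B$ is the transposition on $\mathcal F_B$.

There are two well-known predictions for $\mathcal E$. For adjacent intervals of lengths $\ell_1,\ell_2$ in a critical chain with central charge $c$, Calabrese, Cardy and Tonni [9] obtained $\frac c4\ln\frac{\ell_1\ell_2}{\ell_1+\ell_2}$ by the replica method. Numerical support for the Ising chain is given in [10]. For a two-dimensional lattice Fermi gas, Eisler and Zimborás [11] conjectured a formula of the type (1.2) in which only the common boundary appears.

We know of no proof of either prediction. The negativity is not the trace of a function of $G$, and $\rho_G^{T_B}$ is not Gaussian but a combination of two Gaussian operators [12]. This representation leads to numerically computable bounds [13] and to a fermionic variant of the negativity [14]. The variant has been studied by Riemann–Hilbert methods in one dimension [15], and general bounds on it yield area laws when correlations decay [16].

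This paper proves the conjecture of [11] in all dimensions, and the prediction of [9] for the XX and Ising chains up to a bounded remainder. The strategy comes from [5]. There, the off-diagonal block of a Fermi projection is compared with that of a solvable reference, and a Hilbert–Schmidt estimate is carried to small Schatten classes by interpolation. Our reference is a state in which $A$, $B$ and the rest of space are entangled only in pairs. Such states are called triangle states in [17]. We construct the reference from $P$ itself, and we show that the negativity depends stably on the covariance.

We also treat the lattice. There $\Gamma\subset\mathbb T^d$, and (1.1) defines a projection on $\ell^2(\mathbb Z^d)$.

**Assumption 1.** Let $d\ge2$.

(i) The sets $A,B\subset\mathbb R^d$ are disjoint. Both of them, and the interior $D$ of $\overline{A\cup B}$, are bounded Lipschitz domains with piecewise $C^1$-boundary.

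(ii) In the continuum, $\Gamma$ is as in (1.2), $A_L:=LA$ and $B_L:=LB$.

(iii) On the lattice, $\Gamma$ is the interior of a smooth compact submanifold with boundary, or $d=2$ and $\Gamma=\{|k_1|+|k_2|<\pi\}$. The sets $A_L,B_L\subset\mathbb Z^d$ are disjoint and differ from $LA\cap\mathbb Z^d$ and $LB\cap\mathbb Z^d$ in $O(L^{d-1})$ sites.

Part (iii) covers every regular Fermi energy of a smooth dispersion relation. It also covers the nearest-neighbour model on the square lattice at every filling.

**Definition 2.** On the lattice, $E(A:B)$ stands for any quantity with $E_{\rm dist}\le E\le E_{\rm pur}$. Here $E_{\rm dist}$ is the distillable entanglement of $\rho_G$, without superselection rules. The entanglement of purification $E_{\rm pur}$ is the infimum of the von Neumann entropy of $AA'$ over all purifications on $AA'BB'$.

Examples are the entanglement cost, the entanglement of formation, the squashed entanglement and the relative entropy of entanglement [18, 19].

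**Theorem 3.** *Under Assumption 1, as $L\to\infty$,*
$$\mathcal E(A_L:B_L)=\tfrac18\,J(\partial A\cap\partial B)\,L^{d-1}\ln L+o(L^{d-1}\ln L).\tag{1.5}$$
*On the lattice, the same formula holds for $E(A_L:B_L)$ with $\frac1{12}$ in place of $\frac18$.*

In one dimension we obtain more.

**Theorem 4.** *Let $\Gamma\subset\mathbb T$ be a finite union of arcs with $\nu$ boundary points. Let $A,B\subset\mathbb Z$ be intervals with $\ell_1$ and $\ell_2$ sites at distance $r\ge1$. Then*
$$\mathcal E(A:B)=\frac\nu8\,\ln\Big(1+\frac{\ell_1\ell_2}{r(\ell_1+\ell_2)}\Big)+O(1),\tag{1.6}$$
*and the same formula holds for $E(A:B)$ with $\frac\nu{12}$ in place of $\frac\nu8$. The remainders are bounded uniformly in $\ell_1,\ell_2$ and $r$.*

**Remarks 5.** (i) Both theorems apply to the fermionic negativity $\ln\|\rho_+\|_1$ of [14] as well. By [12], $\rho_G^{T_B}=\frac{1-i}2\rho_++\frac{1+i}2\rho_-$, where conjugation with $(-1)^{N_B}$ exchanges $\rho_+$ and $\rho_-$. This relation can be solved for $\rho_+$, with coefficients of the same modulus. So the two negativities differ by at most $\ln\sqrt2$.

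(ii) We do not prove that the remainder in (1.6) converges. In particular, the bounded dependence on $\ell_1/\ell_2$ predicted in [9] is not resolved.

Adjacent blocks in spin chains are covered too. Ground states are understood as limits of the ground states of finite open chains.

**Corollary 6.** *Consider the XX chain $-\sum_n(\sigma^x_n\sigma^x_{n+1}+\sigma^y_n\sigma^y_{n+1}+\mu\sigma^z_n)$ with $|\mu|<2$, for which $c=1$, or the critical Ising chain $-\sum_n(\sigma^x_n\sigma^x_{n+1}+\sigma^z_n)$, for which $c=\frac12$. Uniformly in $\ell_1,\ell_2$, two adjacent blocks of $\ell_1$ and $\ell_2$ spins have ground-state negativity*
$$\mathcal E=\frac c4\ln\frac{\ell_1\ell_2}{\ell_1+\ell_2}+O(1).$$

## II. Proof of Theorems 3 and 4

Both theorems rest on an inequality which holds for every Fermi projection, Theorem 7 below. We first fix some notation.

The letter $K$ denotes constants which may change from line to line. We write $\|\cdot\|_q$ for the Schatten (quasi-)norms and recall that $\|\cdot\|_q^q$ is subadditive for $q\le1$. For positive operators in the Schatten class of order $q>0$,
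$$\|X^{1/2}-Y^{1/2}\|_{2q}^{2q}\le K_q\|X-Y\|_q^q.\tag{2.1}$$
This is Ricard's extension [20] of the Birman–Koplienko–Solomyak inequality.

For $\alpha\in\{\frac12,1\}$ define $g_\alpha$ on $[0,\frac12]$ by $g_\alpha(\sqrt{\lambda(1-\lambda)})=h_\alpha(\lambda)$, and continue it as a constant. Then $g_{1/2}(s)=\ln(1+2s)$ on $[0,\frac12]$, and $g_1'(s)=2u/\sinh u$ at $s=1/(2\cosh u)$. Both functions have Lipschitz constant $2$. Mirsky's inequality $\sum_j|s_j(X)-s_j(Y)|\le\|X-Y\|_1$ for singular values therefore gives
$$\big|\operatorname{tr}g_\alpha(|X|)-\operatorname{tr}g_\alpha(|Y|)\big|\le2\|X-Y\|_1.\tag{2.2}$$
The entropy of the modes in the range of a projection $\Pi$ is
$$S_\alpha(\Pi):=\operatorname{tr}h_\alpha(\Pi P\Pi)=\operatorname{tr}g_\alpha\big(|(1-\Pi)P\Pi|\big).\tag{2.3}$$

**Theorem 7.** *Let $P$ be an orthogonal projection on $\mathfrak h_A\oplus\mathfrak h_B\oplus\mathfrak h_C$, with $\mathfrak h_A$ and $\mathfrak h_B$ finite-dimensional. Denote the projections onto the summands by $1_A,1_B,1_C$. Set*
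$$\delta:=\sum_{(Y,X,Z)}\|1_YP1_XP1_Z\|_{1/4}^{1/4},$$
*where the sum runs over the permutations of $(A,B,C)$, and*
$$\Sigma_\alpha:=\operatorname{tr}g_\alpha(|1_BP1_A|),\qquad I_\alpha:=S_\alpha(1_A)+S_\alpha(1_B)-S_\alpha(1_A+1_B).$$
*Then, with a universal constant $K$ and for $\alpha\in\{\frac12,1\}$,*
$$|\mathcal E(A:B)-\Sigma_{1/2}|+|E(A:B)-\Sigma_1|+|\tfrac12I_\alpha-\Sigma_\alpha|\le K\delta .$$

The relation $\mathcal E\approx\frac12I_{1/2}$ was proposed for quantum quenches in [21], and it was derived for early times in quantum circuits in [22].

*Proof.* The space $(\mathfrak h_A\oplus\mathfrak h_B)+P(\mathfrak h_A\oplus\mathfrak h_B)$ reduces $P$, $1_A$, $1_B$ and $1_C$. Restricting to it, we may assume that $\mathfrak h_C$ is finite-dimensional too.

We use the following fact. Given subspaces $\mathfrak k_A\subset\mathfrak h_A$ and $\mathfrak k_B\subset\mathfrak h_B$, factorise the Fock space as in (1.3), in the order $\mathfrak k_A^\perp,\mathfrak k_A,\mathfrak k_B,\mathfrak k_B^\perp$. Tracing out the two outer factors gives the quasi-free state whose covariance is the compression to $\mathfrak k_A\oplus\mathfrak k_B$. Indeed, the parity of the first factor cancels in even monomials, and odd monomials have expectation zero. Neither $\mathcal E$ nor $E_{\rm dist}$ increases under such local partial traces.

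*Step (i). The reference state.* Lemma 9 below provides decompositions $1_X=\Pi_{XY}+\Pi_{XZ}$ into orthogonal projections. It also provides a projection $P_0$ with $\|P-P_0\|_1\le K\delta$ which commutes with
$$\Pi_1:=\Pi_{AB}+\Pi_{BA},\qquad \Pi_2:=\Pi_{AC}+\Pi_{CA},\qquad \Pi_3:=\Pi_{BC}+\Pi_{CB}.\tag{2.4}$$
A superscript $0$ will indicate that $P$ is replaced by $P_0$. By (2.2) and (2.3), this replacement changes $\Sigma_\alpha$ and every $S_\alpha(\Pi)$ by at most $K\delta$.

The entropies $S^0_\alpha$ are additive over the three blocks, and $S_\alpha^0(\Pi_i)=0$. Since $1_BP_01_A=\Pi_{BA}P_0\Pi_{AB}$, we have
$$S^0_\alpha(\Pi_{AB})=S^0_\alpha(\Pi_{BA})=\Sigma^0_\alpha .$$
The contributions of $\Pi_{AC}$ and $\Pi_{BC}$ cancel in $I^0_\alpha$. Hence $I^0_\alpha=2\Sigma^0_\alpha$, which proves the estimate for $I_\alpha$.

*Step (ii). Upper bounds.* Give the modes of $\Pi_{CA}$ to $A$ and those of $\Pi_{CB}$ to $B$. The pure state with covariance $P$ is then a bipartite purification of $\rho_G$. The negativity of a pure state is the Rényi entropy of order $\frac12$ of its marginal [8]. Consequently,
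$$\mathcal E\le S_{1/2}(1_A+\Pi_{CA}),\qquad E_{\rm pur}\le S_1(1_A+\Pi_{CA}).$$
As $1_A+\Pi_{CA}=\Pi_{AB}+\Pi_2$, we have $S^0_\alpha(1_A+\Pi_{CA})=\Sigma^0_\alpha$. Both upper bounds follow.

*Step (iii). Lower bounds.* Discard all modes outside the range of $\Pi_1$. The hashing inequality [23] states that $E_{\rm dist}$ is at least the entropy of a marginal minus the entropy of the joint state. Thus
$$E_{\rm dist}\ge S_1(\Pi_{AB})-S_1(\Pi_1)\ge\Sigma_1-K\delta .$$
The remaining covariance $\Pi_1P\Pi_1$ differs from the projection $\Pi_1P_0\Pi_1$ by at most $K\delta$ in trace norm. The latter describes a pure state with negativity $\Sigma^0_{1/2}$. Lemma 8 below now gives $\mathcal E\ge\Sigma_{1/2}-K\delta$. ∎

*Proof of Theorem 3.* We start with the geometry. At almost every boundary point, a Lipschitz domain has Lebesgue density $\frac12$. The density of $D$ is the sum of those of $A$ and $B$. Therefore
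$$\mathcal T:=\partial A\cap\partial B\cap\partial D\quad\text{has surface measure zero.}\tag{2.5}$$
Outside $\mathcal T$, the boundary $\partial D$ coincides with the symmetric difference of $\partial A$ and $\partial B$. This gives
$$J(\partial A)+J(\partial B)-J(\partial D)=2J(\partial A\cap\partial B).$$

On the lattice, a change of $O(L^{d-1})$ sites alters $S_\alpha$ by $O(L^{d-1})$. So (1.2) in the continuum, and Lemma 11 on the lattice, yield
$$\tfrac12I_\alpha=\frac{1+\alpha}{24\alpha}\,J(\partial A\cap\partial B)\,L^{d-1}\ln L+o(L^{d-1}\ln L).$$
By Lemma 10, $\delta=o(L^{d-1}\ln L)$. On the lattice the claim now follows from Theorem 7.

In the continuum it remains to extend the bound $|\mathcal E-\frac12I_{1/2}|\le K\delta$ to the infinite-dimensional spaces $L^2(A_L)$ and $L^2(B_L)$, for fixed large $L$. The operator $1_{LD}P$ belongs to every Schatten class, because $1_{LD}P1_{LD}$ is trace class and $S_\alpha(LD)<\infty$ for all $\alpha>0$.

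Approximate $1_{A_L}$ and $1_{B_L}$ from below by increasing finite-rank projections, and add the omitted modes to $\mathfrak h_C$. Then $\delta$ and $I_{1/2}$ converge to their original values, and the truncated covariances $G_n$ converge to $G$ in trace norm. By Lemma 8, both $\rho_{G_n}$ and $\rho_{G_n}^{T_B}$ are Cauchy in trace norm. Their limits are $\rho_G$ and $\rho_G^{T_B}$, so $\mathcal E$ converges too. ∎

*Proof of Theorem 4.* The complement of $A\cup B$ consists of at most three intervals. Hence $\delta=O(1)$ by Lemma 12(i). Theorem 7 and Lemma 12(ii) give the claim, since $\ell_1\ell_2/(\ell_1+\ell_2)$ lies between $\frac12\min\{\ell_1,\ell_2\}$ and $\min\{\ell_1,\ell_2\}$. ∎

*Proof of Corollary 6.* The Jordan–Wigner transformation [24] identifies the state of two adjacent XX blocks with $\rho_G$, where $\Gamma$ is an arc. Theorem 4 applies with $\nu=2$ and $r=1$.

The Ising chain becomes $i\sum_x\gamma_x\gamma_{x+1}$, with two Majorana operators per spin. As in [25], we take a second copy $\gamma'$ and set $a_x:=(\gamma_x+i\gamma'_x)/2$. The sum of the two Hamiltonians is $2i\sum_x(a_x^*a_{x+1}-a_{x+1}^*a_x)$, whose Fermi sea is a half circle. The blocks become adjacent intervals with $2\ell_1$ and $2\ell_2$ sites.

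Let $\rho$ be the state of the two Ising blocks. In the order $A,B,A',B'$, the doubled state is $\rho\otimes\rho$. Its negativity between $AA'$ and $BB'$ is $2\mathcal E$. Passing to the order $A,A',B,B'$ conjugates it with the involution
$$(-1)^{N_{A'}N_B}=1_{\{N_{A'}\text{ even}\}}\otimes1+1_{\{N_{A'}\text{ odd}\}}\otimes(-1)^{N_B}.$$
By (2.6) below, this changes the negativity by at most $\ln4$. The subsequent passage to the modes $a_x$ takes place within $AA'$ and within $BB'$, and is implemented by a product unitary. Theorem 4 now gives $2\mathcal E=\frac14\ln\frac{\ell_1\ell_2}{\ell_1+\ell_2}+O(1)$. ∎

The first lemma controls the negativity even when the two states are nearly orthogonal. We write $\|X\|_{\rm pt}:=\|X^{T_B}\|_1$. In finite dimensions, (1.4) defines $\rho_G$ for an arbitrary operator $G$.

**Lemma 8.** *For all operators $G,G'$ on a finite-dimensional space $\mathfrak h_A\oplus\mathfrak h_B$,*
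$$\|\rho_{G'}-\rho_G\|_{\rm pt}\le\big(e^{8\|G'-G\|_1}-1\big)\|\rho_G\|_{\rm pt}.$$
*The same bound holds with $\|\cdot\|_1$ in place of $\|\cdot\|_{\rm pt}$. In particular, the negativities differ by at most $8\|G'-G\|_1$.*

*Proof.* For product operators $X=X_A\otimes X_B$ and $Y=Y_A\otimes Y_B$, we have $(X\rho Y)^{T_B}=(X_A\otimes Y_B^T)\rho^{T_B}(Y_A\otimes X_B^T)$. Hence
$$\|X\rho Y\|_{\rm pt}\le\|X\|\,\|Y\|\,\|\rho\|_{\rm pt}.\tag{2.6}$$

Next we claim that
$$\rho_{G+|u\rangle\langle v|}=\rho_G+\mathcal D_{u,v}\,\rho_G,\qquad \mathcal D_{u,v}\,\rho:=\big[\{\rho,a^*(u)\},a(v)\big].\tag{2.7}$$
This is an operator form of the convolution rule for Grassmann Gaussians. To check it, let $M$ be the monomial in (1.4). Cyclicity of the trace gives
$$\operatorname{tr}\big((\mathcal D_{u,v}\rho)M\big)=\operatorname{tr}\big(\rho\,\{a^*(u),[a(v),M]\}\big).$$
For $n\ne m$, both sides of (2.7) vanish on $M$ by gauge invariance. For $n=m$, the anticommutation relations give
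$$\{a^*(u),[a(v),M]\}=\sum_{i,j}(-1)^{i+j}\langle f'_i,u\rangle\langle v,f_j\rangle M_{ij},$$
where $M_{ij}$ is $M$ without $a(f_i')$ and $a^*(f_j)$. Its expectation is the cofactor expansion of the change of the determinant in (1.4) under the rank-one perturbation. This proves (2.7).

By (1.3), $a(f)$ is a sum of two product operators whose norms add up to at most $\sqrt2\|f\|$. As $\mathcal D_{u,v}$ has four terms, (2.6) bounds its norm by $8\|u\|\|v\|$, with respect to either $\|\cdot\|_{\rm pt}$ or $\|\cdot\|_1$.

Finally, write $G'-G=\sum_j|u_j\rangle\langle v_j|$ with $\sum_j\|u_j\|\|v_j\|=\|G'-G\|_1$. Then $\rho_{G'}=\prod_j(1+\mathcal D_{u_j,v_j})\rho_G$, and the bound follows. ∎

**Lemma 9.** *In the setting of Theorem 7, let all three spaces be finite-dimensional. There are decompositions $1_X=\Pi_{XY}+\Pi_{XZ}$ into orthogonal projections, for $\{X,Y,Z\}=\{A,B,C\}$, and an orthogonal projection $P_0$ which commutes with the operators (2.4) and obeys $\|P-P_0\|_1\le K\delta$.*

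*Proof.* We write $M\approx_qM'$ if $\|M-M'\|_q^q\le K\delta$. All operators below have universally bounded norms, so $\approx_q$ implies $\approx_{q'}$ for $q\le q'\le1$. Set $R:=2P-1$ and $R_{XY}:=1_XR1_Y$. Then $R^2=1$, and $R_{YX}R_{XZ}\approx_{1/4}0$ for distinct $X,Y,Z$.

On $\mathfrak h_A$ consider
$$b:=R_{AA},\qquad x:=|R_{BA}|,\qquad y:=|R_{CA}|.$$
These satisfy $b^2+x^2+y^2=1$. The polar decompositions of $R_{BA}$ and $R_{CA}$ show that $xy\approx_{1/4}0$. The $AB$-block of $R^2=1$ gives $bR_{AB}\approx_{1/4}-R_{AB}R_{BB}$. Together with its adjoint, this implies
$$bx^2\approx_{1/4}-R_{AB}R_{BB}R_{BA}\approx_{1/4}x^2b .$$
Also $[b,y^2]=-[b,x^2]\approx_{1/4}0$.

The unitary $U:=(b-i)(b+i)^{-1}$ obeys $[U,M]=2i(b+i)^{-1}[b,M](b+i)^{-1}$ for every $M$. Hence $Ux^2U^*\approx_{1/4}x^2$. By (2.1), $UxU^*\approx_{1/2}x$, that is, $[b,x]\approx_{1/2}0$. Likewise $[b,y]\approx_{1/2}0$.

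It follows that $W:=b+i(x-y)$ is almost unitary:
$$W^*W=1-xy-yx+i[b,x-y]\approx_{1/2}1 .$$
Write $W=W_0|W|$ with $W_0$ unitary. Since $|t-1|\le|t^2-1|$ for $t\ge0$, we get $W\approx_{1/2}W_0$. Now $W_0=b_0+iz$, where $b_0$ and $z$ are commuting self-adjoint operators with $b_0^2+z^2=1$. We conclude that
$$b_0\approx_{1/2}b,\qquad z\approx_{1/2}x-y,\qquad z^2\approx_{1/2}1-b^2\approx_{1/2}(x+y)^2 .$$
A second use of (2.1) gives $|z|\approx_1x+y$. So the positive and negative parts of $z$ satisfy $z_+\approx_1x$ and $z_-\approx_1y$.

Define $\Pi_{AB}:=1_{]0,\infty[}(z)$ and $\Pi_{AC}:=1_A-\Pi_{AB}$. These projections commute with $b_0$, and $\Pi_{AC}z_+=\Pi_{AB}z_-=0$. Therefore
$$\Pi_{AB}R\,\Pi_{AC}\approx_10,\qquad \Pi_{AC}R_{AB}\approx_10,\qquad \Pi_{AB}R_{AC}\approx_10.\tag{2.8}$$

We carry out the same construction on $\mathfrak h_B$ and $\mathfrak h_C$. Then $\Pi_{XY}R\,\Pi_{X'Y'}\approx_10$ whenever $\{X,Y\}\neq\{X',Y'\}$. For $X=X'$ this is the first relation in (2.8). Otherwise $Y\ne X'$ or $Y'\ne X$, and one of the other two relations or its adjoint applies.

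Thus $P\approx_1P':=\sum_i\Pi_iP\Pi_i$, and so $P'-P'^2\approx_10$. The projection $P_0:=1_{]1/2,\infty[}(P')$ commutes with the $\Pi_i$ and satisfies $|P'-P_0|\le2(P'-P'^2)$. ∎

From now on, $Q_\Gamma:=(1-1_{L\Lambda})P1_{L\Lambda}$, where $\Lambda$ is as in (1.2) and $P$ has Fermi sea $\Gamma$. Since $[\lambda(1-\lambda)]^{1/16}\le Kh_{1/16}(\lambda)$, the asymptotics (1.2) implies, in the continuum,
$$\|Q_\Gamma\|_{1/8}^{1/8}=O(L^{d-1}\ln L).\tag{2.9}$$

**Lemma 10.** *Under Assumption 1, the partition into $A_L$, $B_L$ and the rest has $\delta=o(L^{d-1}\ln L)$.*

*Proof.* Let $C:=\mathbb R^d\setminus\overline D$. We may replace the three projections by $1_{LA}$, $1_{LB}$ and $1_{LC}$. On the lattice this is a perturbation of rank $O(L^{d-1})$.

Let $\mathcal N(s)$ be the set of points within distance $s$ of each of $A$, $B$ and $C$. Its volume satisfies
$$|\mathcal N(s)|=o(s)\quad\text{as }s\searrow0.\tag{2.10}$$
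To see this, fix $\varepsilon>0$ and let $\mathcal T_\varepsilon$ be the $\varepsilon$-neighbourhood of $\mathcal T=\overline A\cap\overline B\cap\overline C$. For small $s$, compactness shows that $\mathcal N(s)$ lies within distance $s$ of $\partial A\cap\mathcal T_\varepsilon$. Since $\partial A$ is Lipschitz, $|\mathcal N(s)|$ is at most $Ks$ times the surface measure of $\partial A\cap\mathcal T_{2\varepsilon}$. By (2.5), this measure vanishes as $\varepsilon\to0$.

Plancherel's theorem gives
$$\int\mathrm dz\,|P(z)|^2|e^{ih\cdot z}-1|^2=(2\pi)^{-d}|\Gamma\triangle(\Gamma+h)|\le K|h|.$$
Averaging over $h\in[-1/t,1/t]^d$, we find
$$\int_{|z|\ge t}\mathrm dz\,|P(z)|^2\le K/t.\tag{2.11}$$

Fix a permutation $(Y,X,Z)$ and set $M:=1_{LY}P1_{LX}P1_{LZ}$. Let $X_1$ consist of the points of $X$ which are at least as close to $Z$ as to $Y$, and let $X_2:=X\setminus X_1$. Then
$$\|M\|_2\le\|1_{LY}P1_{LX_1}\|_2+\|1_{LX_2}P1_{LZ}\|_2 .$$
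If $x\in X_1$ and $x+h\in Y$, then $x\in\mathcal N(|h|)$. The same is true if $x\in X_2$ and $x+h\in Z$. In both cases one of the two sets is contained in $D$. Hence
$$\|M\|_2^2\le4L^d\int\mathrm dz\,|P(z)|^2\min\{|\mathcal N(|z|/L)|,|D|\}.$$
The regions $|z|\le1$ and $|z|\ge L$ contribute $O(L^{d-1})$. By (2.11), each of the $O(\ln L)$ dyadic shells in between also contributes $O(L^{d-1})$. By (2.10), for any $\varepsilon>0$, all but a bounded number of these shells contribute at most $\varepsilon L^{d-1}$. So $\|M\|_2^2=o(L^{d-1}\ln L)$.

On the lattice the integrals become sums. The argument is unchanged, because $L\mathcal N(s)$ contains at most $L^d|\mathcal N(s+\sqrt d/L)|$ sites.

The factor $1_{LY}P1_{LX}$ is a block of $Q_\Gamma$ or of its adjoint, for $\Lambda=A$ or $\Lambda=B$. So $\|M\|_{1/8}^{1/8}=O(L^{d-1}\ln L)$ by (2.9), which holds on the lattice by Lemma 11. We now interpolate as in [5]. Hölder's inequality for the singular values gives
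$$\|M\|_{1/4}^{1/4}\le\big(\|M\|_{1/8}^{1/8}\big)^{14/15}\big(\|M\|_2^2\big)^{1/15}=o(L^{d-1}\ln L).\qquad∎$$

**Lemma 11.** *Let $\Gamma\subset\mathbb T^d$ be as in Assumption 1(iii). Then (2.9), and (1.2) for $\alpha\in\{\frac12,1\}$, hold on the lattice.*

*Proof. Step (i). Small Fermi seas.* Suppose first that $\Gamma$ is a domain as in (1.2) whose closure lies in a translate of $]-\pi,\pi[^d$. Conjugation with a plane wave removes the translation.

Let $P$ be the continuum projection. Choose a Schwartz function $\varphi$ whose Fourier transform $\int\mathrm dx\,\varphi(x)e^{-ik\cdot x}$ equals $1$ on $\Gamma$ and is supported in $]-\pi,\pi[^d$. Put $\varphi_n:=\varphi(\cdot-n)$. Every $f$ in the range of $P$ satisfies
$$f(n)=\langle\varphi_n,f\rangle,\qquad f=\sum_{n\in\mathbb Z^d}f(n)\varphi_n.$$
Restriction to $\mathbb Z^d$ maps this range unitarily onto the range of the lattice projection. The lattice counterpart of $M:=P1_{L\Lambda}P$ is therefore equivalent to $M':=\sum_{n\in L\Lambda}P|\varphi_n\rangle\langle\varphi_n|P$. We have
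$$M'-M=\sum_nP\,\big|(1_{L\Lambda}(n)-1_{L\Lambda})\varphi_n\big\rangle\langle\varphi_n|\,P .$$
The norm of the $n$-th term decays faster than any power of $\operatorname{dist}(n,L\partial\Lambda)$. Hence $\|M'-M\|_q^q=O(L^{d-1})$ for every $q\in\,]0,1]$.

The non-zero singular values of $Q_\Gamma$ are the non-zero eigenvalues of $(M-M^2)^{1/2}$, and likewise on the lattice. Apply (2.1) with $q=\frac1{16}$ and with $q=\frac12$, and use (2.2). Both statements then carry over from the continuum.

*Step (ii). Smooth Fermi seas.* Let open sets $U,V$ cover $\mathbb T^d$. Choose smooth $u,v\ge0$ supported in $U$ and $V$, respectively, with $u^2+v^2=1$. The matrix Fourier multiplier $\mathcal R:=\begin{pmatrix}u&v\\-v&u\end{pmatrix}$ is unitary, and pointwise
$$\mathcal R\,(1_{\Gamma\cap U}\oplus1_{\Gamma\cap V})\,\mathcal R^*=1_\Gamma\oplus1_{\Gamma\cap U\cap V}.$$
Its kernel decays rapidly. Summing over columns, we get $\|[\mathcal R,1_{L\Lambda}]\|_q^q=O(L^{d-1})$ for $q\in\,]0,1]$. Up to errors of this size, $Q_{\Gamma\cap U}\oplus Q_{\Gamma\cap V}$ is thus unitarily equivalent to $Q_\Gamma\oplus Q_{\Gamma\cap U\cap V}$.

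The coefficient $J$ obeys the corresponding sum rule, because the two pairs of sets agree on $U$ and on $V$. So both statements hold for $\Gamma$ once they hold for $\Gamma\cap U$, $\Gamma\cap V$ and $\Gamma\cap U\cap V$.

We apply this to each coordinate in turn, covering the circle by two arcs whose closures are proper subsets. By Sard's theorem, the endpoints can be chosen so that $\partial\Gamma$ is transversal to all faces of the resulting boxes. Each piece is then a finite union of domains as in Step (i), with disjoint closures. Further applications, with $\Gamma\cap U\cap V=\emptyset$, separate these components.

*Step (iii). The square $|k_1|+|k_2|<\pi$.* Cut off four corner triangles of size $\varepsilon$, leaving an octagon $\Gamma_\varepsilon$. Step (i) applies to all five pieces. As $Q_\Gamma$ is additive in $\Gamma$, this gives (2.9).

Since $s\le g_{1/2}(s)$ on $[0,\frac12]$, formula (1.2) for the triangles gives $\|Q_\Gamma-Q_{\Gamma_\varepsilon}\|_1\le K\varepsilon L\ln L$ for large $L$. The coefficient $J$ changes by $O(\varepsilon)$. Use (2.2) and let $\varepsilon\to0$. ∎

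**Lemma 12.** *Assume the hypotheses of Theorem 4. The following statements hold with constants depending only on $\Gamma$.*

*(i) For any three disjoint intervals $X,Y,Z\subset\mathbb Z$, bounded or not, $\|1_YP1_XP1_Z\|_{1/4}^{1/4}\le K$.*

*(ii) With $m:=\min\{\ell_1,\ell_2\}$ and $\alpha\in\{\frac12,1\}$,*
$$\Big|\Sigma_\alpha-\nu\,\frac{1+\alpha}{24\alpha}\ln\Big(1+\frac mr\Big)\Big|\le K .$$

*Proof.* Let $k_1,\dots,k_\nu$ be the boundary points of $\Gamma$. For $z\ne0$,
$$P(z)=\sum_{j=1}^\nu\pm\frac{e^{ik_jz}}{2\pi iz}.$$

(i) Let $I$ be an interval of at most $n$ sites with centre $x_0$, and let $I'$ be a set at distance at least $n$ from $I$. For $x\in I$ and $y\in I'$, expand
$$\frac1{y-x}=\sum_{p\ge0}\frac{(x-x_0)^p}{(y-x_0)^{p+1}}.$$
The $p$-th term has rank one and norm at most $K2^{-p}$. Hence $\|1_{I'}P1_I\|_{1/4}^{1/4}\le K$.

It suffices to split $X=X_1\cup X_2$ so that this bound applies to $1_YP1_{X_1}$ and to $1_{X_2}P1_Z$. If $X$ lies between $Y$ and $Z$, cut it in the middle and let $X_1$ be the half nearer to $Z$. If $Z$ lies between the others and has $n$ sites, let $X_1$ consist of the (at most) $n$ sites of $X$ nearest to $Z$. The remaining case follows by taking adjoints.

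(ii) We reduce to a Wiener–Hopf operator, as is classical for the Hilbert matrix [26]. By reflection we may assume that $A$ lies to the left of $B$. Label their sites by $-x$ and $r+y$, with $0\le x<\ell_1$ and $0\le y<\ell_2$. The kernel of $1_BP1_A$ is
$$\sum_j\kappa_j\int_0^\infty\mathrm dt\,e^{-tr}e_{j,t}(y)\,e_{j,t}(x),\qquad e_{j,t}(x):=e^{(ik_j-t)x},\qquad|\kappa_j|=\frac1{2\pi}.$$
The integrand has rank one, and $\|e_{j,t}\|^2\le1+1/t$ in $\ell^2(\mathbb N_0)$. The regions $t>1/r$ and $t<e/m$ contribute at most $K$ in trace norm, since
$$\int_{1/r}^\infty\mathrm dt\,e^{-tr}\Big(1+\frac1t\Big)+\int_0^{e/m}\mathrm dt\,\sqrt{m\Big(1+\frac1t\Big)}\le K.$$
This proves the claim if $\tau:=\lfloor\ln(m/r)\rfloor\le0$.

Otherwise, restrict $t$ to $\Delta:=[e^{-\tau}/r,1/r]$. Replace $e^{-tr}$ by $1$, and let $x,y$ run through all of $\mathbb N_0$. The cost in trace norm is at most
$$K\int_{1/m}^{1/r}\mathrm dt\,(tr+2e^{-tm})\Big(1+\frac1t\Big)\le K .$$
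We arrive at $F^T\kappa F$, where $\kappa:=\operatorname{diag}(\kappa_j)$ and $F:\ell^2(\mathbb N_0)\to L^2(\Delta)^\nu$ is given by $(Ff)_j(t):=\sum_xe_{j,t}(x)f(x)$.

By polar decomposition, its non-zero singular values are those of $\overline M^{1/2}\kappa M^{1/2}$, where $M:=FF^*$ has kernel $(1-e^{i(k_j-k_{j'})-t-t'})^{-1}$. Let $M_0$ have kernel $\delta_{jj'}/(t+t')$. Then $\|M_0\|\le\pi$. The difference $M-M_0$ is a compression of a fixed operator with smooth kernel on $[0,1]^2$, so $\|M-M_0\|_{1/2}\le K$. Now (2.1) gives
$$\|\overline M^{1/2}\kappa M^{1/2}-\kappa M_0\|_1\le K.$$

Under the substitution $t=e^u$, the operator $M_0$ becomes $\nu$ copies of the convolution with $w(u):=1/(2\cosh(u/2))$ on an interval of length $\tau$. Divide the line into unit intervals. Because $w$ and its derivatives decay exponentially, the block of this convolution between the $i$-th and $i'$-th interval has trace norm at most $Ke^{-|i-i'|/2}$. Replacing $w$ by its $\tau$-periodisation therefore costs at most $K$ in trace norm.

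The periodised operator has eigenvalues $\pi/\cosh(2\pi^2n/\tau)$, $n\in\mathbb Z$. By (2.2) and the monotonicity of $g_\alpha$,
$$\Sigma_\alpha=\nu\sum_{n\in\mathbb Z}g_\alpha\Big(\frac1{2\cosh(2\pi^2n/\tau)}\Big)+O(1)=\frac{\nu\tau}{2\pi^2}\int_{\mathbb R}\mathrm du\,g_\alpha\Big(\frac1{2\cosh u}\Big)+O(1).$$
The integral equals $\pi^2/4$ for $\alpha=\frac12$ and $\pi^2/6$ for $\alpha=1$. ∎

**Remark 13.** Theorem 7 and Lemma 8 make no use of translation invariance. For example, let $d\ge3$, let $V$ be bounded with compact support, and consider the Fermi projection of $-\Delta+V$ at a positive energy. Then (1.5) still holds, with the coefficient of $V=0$.

Indeed, it is shown in [5] that the two covariances on a ball of radius $O(L)$ differ by $O(\sqrt{\ln L})$ in Hilbert–Schmidt norm. The local Schatten bounds recorded there show that their difference has $\|\cdot\|_q^q=O(L^d)$ for all $q\in\,]0,1]$. By interpolation, its trace norm is $O(L^{d/2+\varepsilon})$ for every $\varepsilon>0$, hence $o(L^{d-1})$. It remains to apply Lemma 8, which extends to trace-class covariances by the limit taken in the proof of Theorem 3.
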